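# A dynamically convex Reeb flow on the three-sphere that is not right-handed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hryniewicz, Salomão and Siefring asked whether the Reeb flow of every dynamically convex contact form on $S^3$ is right-handed in the sense of Ghys. We show that it is not. Our example is $C^\infty$, and it has unknotted periodic orbits of Conley–Zehnder index 3 and unbounded period. They accumulate on a solenoid whose invariant measure has self-linking zero. It follows that dynamical convexity is not a $C^\infty$-open condition, and that a dynamically convex flow need not be smoothly orbit equivalent to a strictly convex one.

## 1. Introduction

Let $\lambda$ be a contact form on $S^3$, and let $\zeta$ be a nowhere vanishing section of $\ker\lambda$. Such a section is unique up to homotopy. For a periodic Reeb orbit $\gamma$, let $\operatorname{sl}(\gamma)$ be the linking number of $\gamma$ with its push-off along $\zeta$. Let $\rho(\gamma)$ be the rotation number of the linearized flow relative to $\zeta$, in full turns per period.

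The form is *dynamically convex* if every periodic orbit has Conley–Zehnder index at least 3 [HWZ]. Equivalently, $\rho(\gamma)>1$ for every periodic orbit, degenerate or not [FH, §2.1].

A flow is *right-handed* if any two ergodic invariant probability measures, equal or not, link positively [G]. We use the precise definition in [FH, §2.2], and only the following part of it. Suppose the orbit of $P$ returns to $P$ along times $T_n\to\infty$. Let $k(T_n,P)$ be the orbit arc of duration $T_n$, closed by a short arc. If $\mu$ is a non-periodic ergodic measure of a right-handed flow, then for $\mu\times\mu$-almost every $(P,P')$ and all such return times,
$$\liminf_{n\to\infty}\frac{\operatorname{Lk}\big(k(T_n,P),k(T'_n,P')\big)}{T_nT'_n}>0. \tag{1}$$
Ghys proved that every finite collection of periodic orbits of a right-handed flow bounds a global surface of section.

> **Question** ([HSS1, Question 1]). Is the Reeb flow of every dynamically convex contact form on $S^3$ right-handed?

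**Previous results.** The known results give partial positive answers.

- A dynamically convex flow has a disk-like global surface of section [HWZ]. Every unknotted orbit with $\operatorname{sl}=-1$ bounds one [H], and every link of such orbits bounds a global surface of section [HSS1].
- Certain transverse knot types cannot occur as periodic orbits of a dynamically convex flow [HSS2].
- Florio and Hryniewicz [FH] proved right-handedness under an additional quantitative hypothesis on the linearized flow. It covers hypersurfaces $C^2$-close to the round sphere, and lifts of geodesic flows of $0.7225$-pinched two-spheres.

**What is new.** We answer the question in the negative. Normalize the standard contact form so that the Hopf fibres have period 1.

**Theorem A.** *There is a $C^\infty$ contact form $\lambda$ on the standard contact $S^3$ with the following properties.*

1. *It is dynamically convex.*
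2. *For each $n\ge0$ it has an unknotted periodic orbit $\gamma_n$ with $\operatorname{sl}(\gamma_n)=-1$, $\rho(\gamma_n)=3/2$, Conley–Zehnder index 3, and primitive period between $2^{n-1}$ and $2^{n+1}$.*
3. *Its Reeb flow has a uniquely ergodic invariant solenoid whose invariant measure has self-linking zero. In particular, the flow is not right-handed.*

*The form can be chosen equal to the standard one outside an arbitrarily thin neighbourhood of a Hopf fibre, and arbitrarily $C^1$-close to it.*

By [FH], $C^1$ cannot be replaced by $C^2$ here.

**Corollary B.** *The form $\lambda$ is a $C^\infty$-limit of contact forms that are not dynamically convex and that have two periodic orbits with linking number $-1$.*

**Corollary C.** *No diffeomorphism carries the Reeb orbits of $\lambda$ to the characteristics of a closed hypersurface of positive curvature in $\mathbb R^4$.*

Chaidez and Edtmair [CE] found dynamically convex forms on $S^3$ that are not strictly contactomorphic to convex ones. Corollary C also allows arbitrary changes of time.

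We do not decide whether strictly convex flows are right-handed, nor whether two *periodic* orbits of a dynamically convex flow can link non-positively.

**The idea.** Dehornoy and Rechtman [DR] compute the genus of a surface of section from framings along its boundary. For an orbit of a right-handed flow they obtain $2g(\gamma)-1=\operatorname{sl}(\gamma)$, while the self-linking for the framing of the linearized flow is $\operatorname{sl}(\gamma)+\rho(\gamma)$. The Ruelle term $\rho$ is at most linear in the period, so the genus must grow quadratically. Thus a right-handed flow has no long unknotted orbits.

We use this comparison of framings to design a counterexample. Suppose a Möbius band around $\gamma$ makes $r$ turns relative to $\zeta$. Then its boundary has self-linking $4\operatorname{sl}(\gamma)+2r$. A period-doubling cascade in which the Ruelle term is held at $r=3/2$ therefore keeps $\operatorname{sl}=-1$ forever. The work is to make such a cascade smooth while keeping $\rho>1$ on *all* periodic orbits.

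Several tools have familiar origins. Linking numbers along cascades were studied in [GST], and area-preserving period doubling in [EKW]. Our steep forces are inspired by the anti-integrable limit [AA]. The relation between Morse index and rotation for twist maps is classical [M]. Building Reeb flows from disk maps follows [ABHS].

## 2. A renormalizable recurrence

For $G:\mathbb R\to\mathbb R$, a *solution for $G$* is a real sequence $(u_j)_{j\in\mathbb Z}$ with
$$u_{j-1}+u_{j+1}=G(u_j).$$
A *Jacobi sequence* along $u$ is a solution of $\xi_{j-1}+\xi_{j+1}=G'(u_j)\xi_j$.

Fix the constants
$$\delta=10^{-3},\quad \eta=10^{-5},\quad w=\eta/20,\quad \Lambda_k=k+200,\quad r_k=\frac{\delta}{\Lambda_k+2}\qquad(k\ge0).$$
Note that $2r_k<\eta$. Fix also two smooth functions:

- an odd function $q$ with $q(x)=x$ on $[0,1]$, $0\le q'\le1$, and $q'=0$ on $[2,\infty)$;
- an even function $\chi$, equal to 1 on $[-\frac14,\frac14]$, supported in $(-\frac12,\frac12)$, and nonincreasing on $[0,\infty)$.

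Put
$$b_k(x)=\delta\,q(x/r_k)\chi(x),\qquad e(x)=\eta\,q(2x/\eta)\chi(x).$$
We define functions $g_k$ and $G_k$ by
$$g_k(x)=b_k(x-1)+e(x+1)+\frac{w}{\Lambda_k}\,g_{k+1}\Big(\frac{x+1}{w}\Big),\qquad G_k(x)=-2x+g_k(x). \tag{2}$$
Precisely, $g_k$ is the sum of the series obtained by iterating (2).

**Lemma 1.** *Each $g_k$ is smooth, is supported in $[-\frac32,\frac32]$, has integral zero, and satisfies $|g_k|\le3\delta$. Moreover $g_k'\le0$ outside the set*
$$I=[-1-\eta,-1+\eta]\cup[1-\eta,1+\eta].$$

*Proof.* The term of the series containing $b_n$ has $C^r$ norm at most
$$C_r\,\frac{w^{(n-k)(1-r)}\Lambda_n^{\,r}}{\Lambda_k\Lambda_{k+1}\cdots\Lambda_{n-1}}. \tag{3}$$
The denominator grows factorially, so the series converges in every $C^r$. Each term is supported in $[-\frac32,\frac32]$, and has integral zero because $b_n$ and $e$ are odd. Its supremum is at most $2\delta w^{n-k}$, which gives $|g_k|\le3\delta$.

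Finally, $b_k'\le0$ and $e'\le0$ on $\{|x|\ge\eta\}$, and the last term of (2) is supported in $\{|x+1|\le2w\}\subset I$. ∎

Let $a$ be the sequence $a_j=(-1)^j$. Define operators on sequences by
$$(L_kv)_{2j+1}=v_j,\qquad (L_kv)_{2j}=\frac{v_{j-1}+v_j}{\Lambda_k},\qquad D_kv=a+wL_kv.$$
Call a smooth function *harmless* if it is nonincreasing and vanishes on $[-10,10]$. The function
$$h_k(x)=\frac{\Lambda_k}{w}\big(e(wx)-2wx\big)$$
is harmless, since $e'\le2$ everywhere and $e(x)=2x$ for $|x|\le10w$.

**Lemma 2.** *Suppose $|u_{2j}-1|\le r_k$ and $|u_{2j+1}+1|\le\frac14$ for all $j$. Then $u$ is a solution for $G_k$ if and only if $u=D_kv$, where $v$ is a solution for $G_{k+1}+h_k$.*

*In particular, $D_k$ takes solutions for $G_{k+1}$ bounded by 2 to solutions for $G_k$ bounded by 2.*

*Proof.* For $|x|\le r_k$ and $|wy|\le\frac14$, formula (2) gives
$$G_k(1+x)=-2+\Lambda_kx,\qquad G_k(-1+wy)=2+\frac w{\Lambda_k}(g_{k+1}+h_k)(y). \tag{4}$$
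Write $u_{2j+1}=-1+wv_j$. The equations at even indices say exactly that $u=D_kv$. The equations at odd indices then become
$$v_{j-1}+2v_j+v_{j+1}=(g_{k+1}+h_k)(v_j).$$
The last assertion follows because $4w/\Lambda_k\le r_k$ and $h_k$ vanishes on $[-2,2]$. ∎

## 3. The index bound

For an $N$-periodic solution $u$ for $G$, define a quadratic form on $N$-periodic sequences by
$$Q_u(\xi)=\sum_{j\in\mathbb Z/N}\big(G'(u_j)\xi_j^2-2\xi_j\xi_{j+1}\big)=\sum_j\big(G'(u_j)+2\big)\xi_j^2-\sum_j(\xi_j+\xi_{j+1})^2.$$
Its *index* is its number of negative eigenvalues. The period $N$ need not be minimal.

**Proposition 3.** *Let $k\ge0$, let $h$ be harmless, and let $N$ be a positive multiple of 3. For every $N$-periodic solution $u$ for $G=G_k+h$, the index of $Q_u$ is at least 3.*

*Proof.* We argue by induction on $N$, for all $k$ and $h$ at once. Call $j$ *special* if $u_j\in I$, and *ordinary* otherwise. By Lemma 1, if $\xi$ is supported on ordinary indices, then
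$$Q_u(\xi)\le-\sum_j(\xi_j+\xi_{j+1})^2. \tag{5}$$

Let $N=3$. For each $j$ we have
$$-u_j+h(u_j)+g_k(u_j)=u_0+u_1+u_2.$$
Since $h$ is nonincreasing, any two of the $u_j$ differ by at most $6\delta$. If some index were special, the left side would be within $0.1$ of $\mp1$ and the right side within $0.1$ of $\pm3$. So all indices are ordinary. The right side of (5) is negative definite because $N$ is odd, and the index is 3.

Now let $N\ge6$. Suppose three residues mod $N$ are ordinary. The right side of (5) vanishes only on multiples of $a$, so it is negative definite on sequences supported on these three residues, and we are done. We may therefore assume that **at most two residues are ordinary**. Then any six consecutive indices contain two adjacent special ones.

*Step 1: after a shift, $u$ is within $0.1$ of $a$.* Put $y_j=(-1)^ju_j$. Whenever $|y_j|\le10$, we have
$$|y_{j-1}-2y_j+y_{j+1}|\le3\delta.$$
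Let $j$ and $j+1$ be special, so that $y_j$ and $y_{j+1}$ are within $\eta$ of signs $\epsilon,\epsilon'\in\{\pm1\}$. For $1\le n\le6$, as long as the preceding terms stay in $[-10,10]$,
$$|y_{j+n}-\epsilon-n(\epsilon'-\epsilon)|\le(2n-1)\eta+\tfrac32n(n-1)\delta<0.1.$$
If $\epsilon'\ne\epsilon$, then $|y_{j+2}|,|y_{j+3}|,|y_{j+4}|$ are within $0.1$ of $3,5,7$. This gives three ordinary residues, which is excluded.

Hence $\epsilon'=\epsilon$, and $y_{j+1},\dots,y_{j+6}$ are within $0.1$ of $\epsilon$. These six indices contain another adjacent special pair, so we can repeat the argument indefinitely. By periodicity, $N$ is even and $u$ is within $0.1$ of $\pm a$. Shift the indices so that the sign is $+$.

*Step 2: Lemma 2 applies.* Put $c=u-a$. An index $j$ is now special exactly when $|c_j|\le\eta$, and
$$c_{j-1}+2c_j+c_{j+1}=g_k(u_j). \tag{6}$$
For odd $j$, formula (2) gives $|g_k(u_j)|\le3\eta$.

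Suppose $|c_i|>6\eta$ for some even $i$. By (6), one of $i+1,i+2$ is ordinary, and so is one of $i-1,i-2$. Together with $i$, these are three ordinary residues, which is excluded.

Thus $|c_i|\le6\eta$ for even $i$, and (6) gives $|c_j|\le8\eta$ for odd $j$. Applying (6) at an even index $i$ yields
$$|b_k(c_i)|\le28\eta<\delta.$$
But $|b_k(x)|\ge\delta$ for $r_k\le|x|\le\frac14$. Hence $|c_i|<r_k$.

*Step 3: induction.* Since $h$ vanishes near the values of $u$, Lemma 2 gives $u=D_kv$, where $v$ is an $N/2$-periodic solution for $G_{k+1}+h_k$. The integer $N/2$ is a multiple of 3. For every $N/2$-periodic sequence $\tau$, formula (4) gives
$$Q_u(L_k\tau)=\frac1{\Lambda_k}\sum_j\Big((g_{k+1}+h_k)'(v_j)\,\tau_j^2-(\tau_{j-1}+\tau_j)^2\Big)=\frac{Q_v(\tau)}{\Lambda_k}.$$
The form $Q_v$ has index at least 3 by induction, and hence so does $Q_u$. ∎

## 4. An isotopy of the plane

Write $z=x+iy$. A Hamiltonian $H$ generates the equation $\dot z=i\nabla H$. Under the linearized flow, a tangent vector with argument $\theta$ turns with angular velocity $\operatorname{Hess}H(e^{i\theta},e^{i\theta})$.

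Let $V$ be the compactly supported primitive of $g_0$. One *step* consists of the following three Hamiltonian isotopies, performed in order, each with $0\le s\le1$.

| | Isotopy | Hamiltonian |
|---|---|---|
| kick | $(x,y)\mapsto(x,y-sg_0(x))$ | $-V(x)$ |
| shear | $(x,y)\mapsto(x+sy,y)$ | $-y^2/2$ |
| half-turn | $z\mapsto e^{i\pi s}z$ | $\pi(x^2+y^2)/2$ |

To an arbitrary sequence $u$ we associate a planar path $Z(u)$. During step $j$ it moves vertically from $(u_j,u_{j-1}+u_j)$ to $(u_j,-u_j-u_{j+1})$, linearly in $s$. It then follows the shear and the half-turn, and arrives at $(u_{j+1},u_j+u_{j+1})$.

The path $Z(u)$ is linear in $u$. The trajectories of the repeated step are the paths $Z(u)$ with $u$ a solution for $G_0$. The linearized trajectories are the paths $Z(\xi)$ with $\xi$ a Jacobi sequence.

### Sign changes and rotation

Call a sequence $d$ *regular* if $d_j=0$ implies $d_{j-1}d_{j+1}<0$. Sign changes are counted after deleting zeros. Nonzero Jacobi sequences are regular. Each $L_k$ preserves regularity, and neither creates nor removes sign changes, because it inserts a positive multiple of $d_{j-1}+d_j$ between $d_{j-1}$ and $d_j$.

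**Lemma 4.** *If $d$ is regular, then $Z(d)$ avoids the origin. If $i<j$ and $d_i,d_j\neq0$, then the angle swept by $Z(d)$ from index $i$ to index $j$ differs by less than $\pi$ from $\pi$ times the number of sign changes in $d_i,\dots,d_j$.*

*Proof.* During a vertical move, the path stays in one of the half-planes $\pm x>0$ or, by regularity, on one open vertical ray. The other two moves are invertible linear maps. So the path avoids the origin.

Let $\theta$ be a continuous argument of the path, and put $\nu(\theta)=\lfloor\theta/\pi-\frac12\rfloor$. The vertical move preserves $\nu$. The shear followed by the half-turn acts on arguments by an increasing map. This map commutes with translation by $\pi$ and sends $\pi/2$ to $5\pi/4$. Hence each step increases $\nu$ by 0 or 1.

When $d_j\ne0$, its sign is determined by the parity of $\nu$. Consecutive nonzero terms are at most two steps apart. So the increase of $\nu$ equals the number of sign changes. ∎

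For an $N$-periodic trajectory, let $\operatorname{rot}$ denote the rotation number of the linearized isotopy, in full turns per $N$ steps.

**Lemma 5.** *If $3\mid N$, then every $N$-periodic trajectory has $\operatorname{rot}>1$.*

*Proof.* We use Bott's iteration argument. For $|\omega|=1$, let $Q^\omega$ be the Hermitian version of $Q_u$ on complex sequences with $\xi_{j+N}=\omega\xi_j$. Its restriction to $\{\xi_0=0\}$ does not depend on $\omega$. By Proposition 3, every $Q^\omega$ therefore has index at least 2. By continuity, the index is at least 3 for $\omega$ near 1.

The form of $u$ on $nN$-periodic sequences is the direct sum of the forms $nQ^\omega$ with $\omega^n=1$. So its index is at least $(2+c)n$, with $c>0$ independent of $n$.

Its restriction to $\{\xi_0=0\}$ is a tridiagonal form of index at least $(2+c)n-1$. The leading principal minors of this form are the terms $\xi_2,\dots,\xi_{nN}$ of the Jacobi sequence with $\xi_0=0$ and $\xi_1=1$. By Sturm's rule, its index is the number of sign changes in $\xi_1,\dots,\xi_{nN}$. Lemma 4 now gives $2\operatorname{rot}\ge2+c$. ∎

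### Cutting off

We modify the step far from the origin. Take $R\ge10^6$ large.

**The kick.** Use the Hamiltonian $-\chi(y/R)V(x)$. It is supported in the box $B=[-2,2]\times[-R/2,R/2]$, and its flow moves points by less than 1. The angular velocity is
$$-\chi(y/R)\,g_0'(x)\cos^2\theta+O(1/R).$$
So for large $R$, a vertical vector turns by at most $0.01$ in absolute value. Linearized flows preserve the order of arguments, so every vector turns by at least $-\pi-0.01$.

**The shear.** Use the Hamiltonian $-\kappa(|z|)y^2/2$. Here $0\le\kappa\le1$, $\kappa=1$ on $[0,10R]$, and $\kappa$ has compact support. Let $\kappa$ vary so slowly as a function of $\log|z|$ that the Hessian has norm at most $1.01$. Then vectors turn by at least $-1.01$, and $|z|$ changes by a factor of at most $e^{1.01}<3$.

**The half-turn.** Use $z\mapsto e^{isA(|z|)}z$. Here $A$ is smooth and nondecreasing, equals $\pi$ on $[0,10R]$, and equals $4\pi/3$ near infinity. The Hessian of its Hamiltonian has eigenvalues $A(r)$ and $A(r)+rA'(r)$. So vectors turn by at least $\pi$.

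**Proposition 6.** *If $3\mid N$, then every $N$-periodic trajectory of the modified step has $\operatorname{rot}>1$.*

*Proof.* Let $z_j$ be the position at the start of step $j$. If $|z_j|\le R/10$ for all $j$, then nothing has been modified near the trajectory, and Lemma 5 applies.

Otherwise we may assume $|z_0|>R/10$. Since $|z_{j+1}|\ge(|z_j|-1)/3$, we have $|z_j|>10$ for $0\le j\le5$.

At most one of $z_0,\dots,z_5$ lies in $B$. Indeed, the kick takes such a point to some $(x,y)\in B$ with $|y|\ge8$. The next five positions are then $(-1)^n(x+ny,y)$ for $1\le n\le5$, because this part of the trajectory stays in $|z|<10R$ and none of these points lies in $B$.

A step that starts outside $B$ turns every vector by at least $\pi-1.01>2\pi/3$. If $N=3$, periodicity shows that no $z_j$ lies in $B$. So every vector turns by more than $2\pi$ in one period.

If $N\ge6$, the first six steps turn every vector by at least
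$$6(\pi-1.01)-\pi-0.01>3\pi.$$
Every step, wherever it starts, turns vertical vectors positively. It therefore does not decrease the function $\nu$ from the proof of Lemma 4. So the remaining $N-6$ steps together turn every vector by more than $-\pi$.

In both cases every vector turns by more than $2\pi$ in one period. By compactness of the circle of directions, $\operatorname{rot}>1$. ∎

## 5. The contact form

Reparametrize each of the three isotopies so that it is stationary near its endpoints. Let $\Phi_t$ perform three modified steps per unit of time. Outside a disk, $\Phi_t$ is the rotation by an angle $\vartheta(t)$, with $\vartheta(0)=0$ and $\vartheta(t+1)=\vartheta(t)+4\pi$. Put
$$\psi_t=e^{i(2\pi t-\vartheta(t))}\Phi_t.$$
Then $\psi_1=\Phi_1$, and vectors make one turn fewer per unit of time under $\psi$ than under $\Phi$. The isotopy $\psi$ is generated by $\pi|z|^2+K_t(z)$, where $K$ is smooth, compactly supported in $z$, and 1-periodic in $t$.

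For small $\varepsilon>0$, put
$$H_t(z)=\pi|z|^2+\varepsilon^2K_t(z/\varepsilon).$$
This generates the conjugate of $\psi$ by a dilation. Define
$$Y=\{(z_1,z)\in\mathbb C^2:\ \pi|z_1|^2+H_t(z)=1\},\qquad t=\frac{\arg z_1}{2\pi}.$$
The perturbation term has $C^1$ size $O(\varepsilon)$. It is supported where $|z|=O(\varepsilon)$, and there $z_1$ is far from 0. So $Y$ is a smooth star-shaped hypersurface. It is $C^1$-close to the round sphere and equal to it outside a thin tube. Let $\lambda$ be the restriction of the standard Liouville form to $Y$, transferred to $S^3$ radially.

The circle $\{z_1=0\}$ is a Reeb orbit near which $Y$ is round, so it has $\rho=2$. Its complement is a solid torus with coordinates $(t,z)\in\mathbb R/\mathbb Z\times\{\pi|z|^2<1\}$, in which
$$\lambda=(1-H_t)\,dt+\tfrac12(x\,dy-y\,dx).$$
The kernel of $d\lambda$ is spanned by $\partial_t+i\nabla H_t$, and $\lambda$ takes the value $1+O(\varepsilon^2)$ on this vector. So the Reeb orbits are the graphs of the trajectories of $H$. For small $\varepsilon$, Reeb time and $t$ differ by a factor between $\frac12$ and 2.

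We need two facts about these coordinates.

- The circles $z=\text{const}$ are mutually unlinked, and $dt\wedge dx\wedge dy$ is the contact orientation. So the linking number of two disjoint closed braids is the sum, over pairs of strands, of the number of turns made by their difference for $0\le t\le1$.
- On the round sphere we can take $\zeta=(-\bar z,\bar z_1)$, which points in the direction $e^{-2\pi it}$ along the core $z=0$. Deforming $K$ to 0 shows that, on the solid torus in $Y$, the framing $\zeta$ is homotopic to the framing $e^{-2\pi it}$ of the $z$-plane.

By the second fact, turning relative to $\zeta$ along a closed braid equals turning in the plane of the isotopy $\Phi$. A periodic Reeb orbit with $m$ strands corresponds to a $3m$-periodic trajectory of the modified step. Hence it has $\rho=\operatorname{rot}>1$, by Proposition 6. **This proves Theorem A(1)** and the last sentence of Theorem A.

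For a closed braid $\gamma$ with $m$ strands, let $\operatorname{wr}(\gamma)$ be the total number of turns of the differences of all ordered pairs of distinct strands. The two facts give
$$\operatorname{sl}(\gamma)=\operatorname{wr}(\gamma)-m. \tag{7}$$

## 6. The unknotted orbits

Let $\mathcal B$ be the set of sequences bounded by 2, and let $\sigma$ be the shift, $(\sigma u)_j=u_{j+1}$. Each $u\in\mathcal B$ defines a curve in the solid torus: run $Z(u)$ at three steps per unit of time, and multiply by $\varepsilon e^{i(2\pi t-\vartheta(t))}$. If $u$ is a solution for $G_0$, this curve is a Reeb orbit, since it stays away from the cut-offs.

Put $E_n=D_0D_1\cdots D_{n-1}$ and $M_n=L_0L_1\cdots L_{n-1}$. Each $D_k$ maps $\mathcal B$ into the $2w$-neighbourhood of $a$, and $\sigma^2D_k=D_k\sigma$. For $v,v'\in\mathcal B$ we have
$$E_nv-E_nv'=w^nM_n(v-v'). \tag{8}$$
If $i$ is an odd multiple of $2^l$ with $l<n$, then
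$$\sigma^iE_nv-E_nv'=w^lM_l\,d,\quad\text{where $d$ alternates in sign and }1\le|d_j|\le3. \tag{9}$$
Indeed, $d$ is an odd shift of an element of $D_l\mathcal B$ minus another element of $D_l\mathcal B$, so it is within $4w$ of $-2a$. The sequence $M_ld$ is regular, with one sign change every $2^l$ steps.

The zero sequence is a solution for $G_n$. By Lemma 2, $E_n0$ is a $2^n$-periodic solution for $G_0$, and by (9) this period is minimal. Let $\gamma_n$ be the corresponding Reeb orbit. Since 3 is prime to $2^n$, it has $m=2^n$ strands. Its primitive period therefore lies between $2^{n-1}$ and $2^{n+1}$.

**Rotation.** As $g_n$ vanishes near 0, the sequence $sa$ is a solution for $G_n$ when $s$ is small. Differentiating $E_n(sa)$ in $s$ shows that $M_na$ is a Jacobi sequence along $E_n0$. After $3m$ steps it has changed sign three times and returns to its negative. By Lemma 4, $Z(M_na)$ makes exactly $3/2$ turns. Thus $\rho(\gamma_n)=3/2$. The linearized return map has double eigenvalue $-1$, so the Conley–Zehnder index is $\lfloor\rho\rfloor+\lceil\rho\rceil=3$.

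**Knot type.** The curves defined by $E_n(sa)$, for $-1\le s\le1$, sweep out a band. It meets each disk $t=\text{const}$ in $m$ straight segments, which come from the sequences $\sigma^{3b}E_n(sa)$ with $0\le b<m$. By Lemma 4, these segments are nondegenerate because of (8), and pairwise disjoint because of (9).

Since $\sigma^{3m}E_n(sa)=E_n(-sa)$, the band is an embedded Möbius band. Its core is $\gamma_n$. Its boundary is $\gamma_{n+1}$, because $E_na=E_{n+1}0$.

Along the core, the direction of the segments makes $\frac32-m$ turns in the $z$-plane. Count separately the pairs of strands from different segments and from the same segment. This gives
$$\operatorname{wr}(\gamma_{n+1})=4\operatorname{wr}(\gamma_n)+3-2m,\qquad \operatorname{Lk}(\gamma_{n+1},\gamma_n)=2\operatorname{wr}(\gamma_n)+3-2m.$$
By (7), these identities become
$$\operatorname{sl}(\gamma_{n+1})=4\operatorname{sl}(\gamma_n)+3,\qquad \operatorname{Lk}(\gamma_{n+1},\gamma_n)=2\operatorname{sl}(\gamma_n)+3.$$

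The orbit $\gamma_0$ is the core $z=0$, an unknot with $\operatorname{sl}=-1$. By induction, $\operatorname{sl}(\gamma_n)=-1$ and $\operatorname{Lk}(\gamma_{n+1},\gamma_n)=1$ for all $n$. So $\gamma_{n+1}$ is the $(2,1)$-cable of $\gamma_n$. The $(2,1)$-cable of an unknot is an unknot. **This proves Theorem A(2).**

## 7. The solenoid

We now check directly that (1) fails.

By (8), the sequences $E_n0$ converge uniformly to a solution $u^*$ for $G_0$, and $u^*\in E_n\mathcal B$ for every $n$. By (9), if $i-i'$ has 2-adic valuation $l$, then
$$w^l\le\|\sigma^iu^*-\sigma^{i'}u^*\|_\infty\le3w^l.$$
So $i\mapsto\sigma^iu^*$ extends to a continuous injection $\alpha\mapsto u^\alpha$ from the 2-adic integers $\mathbb Z_2$ to the space of solutions. Passing to the limit in (9) shows the following: if $\alpha-\beta$ has valuation $l$, then $u^\alpha-u^\beta$ is regular, with one sign change every $2^l$ steps.

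A solution is determined by two consecutive terms. So we obtain a Cantor set in the disk $t=0$, on which the return map is $\alpha\mapsto\alpha+3$. This translation is minimal, and Haar measure is its only invariant probability measure. The orbits through the Cantor set therefore form a minimal solenoid $\Sigma$ with a unique invariant probability measure $\mu$. This measure is ergodic and gives mass zero to every orbit.

For $\alpha\ne\beta$, let $W(\alpha,\beta)$ be the real number of turns made by the difference of the two corresponding trajectories of $H$ for $0\le t\le1$. The function $W$ is continuous off the diagonal. It is bounded because the vector field is Lipschitz.

If $\alpha-\beta$ has valuation $l$, Lemma 4 gives
$$\lim_{n\to\infty}\frac1n\sum_{b=0}^{n-1}W(\alpha+3b,\beta+3b)=\frac3{2^{l+1}}-1.$$
The term $-1$ is the turn lost in passing from $\Phi$ to $\psi$. The pairs with valuation $l$ have Haar measure $2^{-l-1}$. By invariance and bounded convergence,
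$$\iint W\,d\alpha\,d\beta=\sum_{l\ge0}\frac1{2^{l+1}}\Big(\frac3{2^{l+1}}-1\Big)=3\cdot\frac13-1=0. \tag{10}$$

Let $P,P'\in\Sigma$ lie on different orbits. Let $T_n$ and $T_n'$ be the Reeb times of their $2^n$-th returns to their own disks $t=\text{const}$. These returns converge to $P$ and $P'$, because $3\cdot2^n\to0$ in $\mathbb Z_2$. If the two orbits last crossed $t=0$ at $\alpha$ and $\beta$, then
$$\operatorname{Lk}\big(k(T_n,P),k(T'_n,P')\big)=\sum_{0\le b,b'<2^n}W(\alpha+3b,\beta+3b')+O(2^n).$$
The error comes from the incomplete strands at the ends and from the two closing arcs. A closing arc joins two nearby points of one disk, so it is nearly straight and transverse to the flow. Each of these pieces therefore winds a bounded amount around each strand of the other loop.

The points $\alpha+3b$, for $0\le b<2^n$, meet every coset of $2^n\mathbb Z_2$ exactly once, and the same holds for the points $\beta+3b'$. So the double sum divided by $4^n$ is a Riemann sum for $W$. It converges to (10), because $W$ is bounded and is continuous off a closed null set. Since $T_nT_n'\ge4^{n-1}$, we conclude that
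$$\frac{\operatorname{Lk}\big(k(T_n,P),k(T'_n,P')\big)}{T_nT_n'}\longrightarrow0.$$
This holds for $\mu\times\mu$-almost every pair. So $\mu$ has self-linking zero and (1) fails. **This completes the proof of Theorem A.** ∎

## 8. Proofs of the corollaries

*Proof of Corollary B.* Fix a smooth odd function $g_*$ supported in $[-\frac32,\frac32]$, with $g_*(x)=4x$ on $[-1,1]$. Replace $g_n$ by $g_*$, and redefine $g_{n-1},\dots,g_0$ by (2). Keep $R$, the cut-offs and $\varepsilon$ fixed. By the estimate (3), the new functions $g_0$ converge to the old one in $C^\infty$ as $n\to\infty$. For large $n$ we obtain contact forms $\lambda_n$, and $\lambda_n\to\lambda$ in $C^\infty$.

Let $\mathbf 1$ be the constant sequence with value 1. For $0\le s\le1$, the sequence $s\mathbf 1$ is a solution for $-2x+g_*(x)$. The proof of Lemma 2 is unchanged, so the sequences $E_n(s\mathbf 1)$ define periodic Reeb orbits of $\lambda_n$. By (8), (9) and Lemma 4, they foliate an embedded annulus. One of its boundary components is the braid $\gamma_n$.

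The Jacobi sequence $M_n\mathbf 1$ is periodic and has no sign changes. So these orbits have $\rho=0$, and $\lambda_n$ is not dynamically convex. For the same reason, the annulus induces the framing $\zeta$. Its two boundary orbits therefore have linking number $\operatorname{sl}(\gamma_n)=-1$. ∎

*Proof of Corollary C.* On a closed hypersurface of positive curvature in $\mathbb R^4$, there is a global frame in which the linearized Reeb flow turns with angular velocity bounded below by a positive constant (see [FH, §2.4] or [CE]). So its periodic orbits satisfy $\rho\ge cT$, where $T$ is the period and $c>0$ is a constant.

A diffeomorphism taking orbits to orbits changes periods by a bounded factor. It also conjugates the linearized holonomies and takes a global normal framing to a global normal framing, so it preserves $|\rho|$. But $\rho(\gamma_n)=3/2$ for all $n$, while the periods of the $\gamma_n$ tend to infinity. ∎
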